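# Absence of a metallic phase in two-dimensional systems with non-Hermitian disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider tight-binding lattices whose onsite energies are independent and uniform in a square of side $W$ in the complex plane. Numerical work indicates that this model has a metal-insulator transition in three dimensions (3D) and none in two. We prove that in 2D there is no metallic phase at any $W>0$. With probability tending to one, every eigenfunction of an $N\times N$ lattice, or of a film of fixed thickness, has participation ratio at most $N^{2-\gamma}$ with $\gamma>0$. We also prove that a fractional moment of the Green function decays exponentially in a classical resistance of the lattice. This gives at least power-law decay in 2D, and a localization length at most proportional to the cross-section in strips and 3D bars. Exponential localization in the infinite plane is not established.

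---

Whether a disordered lattice supports extended states depends on its dimension [1,2]. The same question arises for optical media with random gain and loss [3], whose Hamiltonians are not Hermitian and whose eigenvalues fill a region of the complex plane.

The simplest model of such a medium is that of Tzortzakakis, Makris and Economou (TME) [4]. In units of the hopping energy,

$$
(H\psi)_x=E_x\psi_x-\sum_{y\sim x}\psi_y . \tag{1}
$$

Here $x$ runs over a finite connected part $\Lambda$ of the cubic lattice with $n$ sites, and $y\sim x$ denotes nearest neighbors in $\Lambda$. All $\mathrm{Re}\,E_x$ and $\mathrm{Im}\,E_x$ are independent and uniform in $(-W/2,W/2)$. The matrix $H$ is complex symmetric, and its spectrum lies in the disk $|z|\le W+6$.

Huang and Shklovskii [5] studied the level spacings of this model numerically. They found a transition at $W\approx6$ in 3D and only a crossover in 2D. Luo, Ohtsuki and Shindou [6,7] refined the 3D critical parameters, and scaling and field theories were developed in Refs. [8,9]. These methods cannot rigorously exclude a 2D metal at weak disorder. For real $E_x$, a recent preprint [10] gives a proof of pure-point spectrum in 2D at every disorder. It relies on unitary scattering matrices, which are lost when there is gain and loss. The closest rigorous non-Hermitian work we know is that of Han [11], who proves localization for one-dimensional Gaussian block band matrices using an explicit density for the eigenvector.

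In this paper we prove two results for the model (1), both valid at every $W>0$. The first concerns eigenfunctions.

*Fix $W>0$, an integer $h\ge1$ and $q>0$. There is $\gamma>0$ such that, for all large $N$ and with probability at least $1-N^{-q}$, every eigenfunction of the $N\times N\times h$ lattice with $\sum_x|\psi_x|^2=1$ satisfies*

$$
\Big(\sum_x|\psi_x|^4\Big)^{-1}\le\Big(\sum_x|\psi_x|\Big)^2\le N^{2-\gamma}. \tag{2}
$$

The first inequality is Hölder's. Its left side is the participation ratio, which in a metal is proportional to $N^2$. Thus no state anywhere in the spectrum is metallic. Cutting at $|\psi_x|=N^{-1+\gamma/4}$ shows further that each state has all but $N^{-\gamma/4}$ of its weight on at most $N^{2-\gamma/2}$ sites.

The second result concerns $G=(H-z)^{-1}$. Take sites $o$ and $y$ at graph distance $L\ge1$. Let $\beta(r)$ be the largest number of sites in any sphere of radius $0,1,\dots,r$ around $o$, and let $\langle\cdots\rangle$ denote the disorder average.

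*There are $C,c>0$, depending only on $W$, such that for every $\Lambda$ and every $|z|\le W+6$,*

$$
\big\langle|G_{yo}(z)|^{1/2}\big\rangle\le Ce^{-cR},\qquad R=\sum_{r=1}^{L}\frac1{\beta(r)} . \tag{3}
$$

The quantity $R$ is a series resistance of concentric shells. In a film $\beta(r)\le4hr$, so the right side is at most $CL^{-c/(4h)}$. In a bar with $A$ sites per cross-section $\beta(r)\le2A$. Jensen's inequality then gives $\langle\ln|G_{yo}|\rangle\le2\ln C-cL/A$, so the localization length is at most $A/c$. In particular, its ratio to the width of a 2D strip stays bounded, whereas in a metal this ratio diverges [12]. In bulk 3D, $R$ is bounded and Eq. (3) leaves room for the transition of Ref. [5].

Our method is to use $\ln\psi_x$ as variables in place of $E_x$, in the spirit of Kunz and Souillard [13], and to deform them slowly as in the Mermin–Wagner theorem [14]. Sabot [15] and Kozma and Peled [16] used such deformations for the vertex-reinforced jump process, where a nonlocal determinant is controlled by log-convexity. Here the determinant is holomorphic, and subharmonicity takes the place of convexity. Freezing a deformation near bad sites follows Refs. [17,18], and deriving decay of fractional moments from fluctuations follows Refs. [19,20]. The main additional difficulty is that the deformation is singular near zeros of $\psi$. We first control these zeros, then construct the deformation, and then prove Eqs. (2) and (3).

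We begin with estimates for determinants at fixed $|z|\le W+6$. Below, $C$ denotes constants that depend only on $W$ and may change from line to line. Put $u_x=E_x-z$, $\partial_x=\partial/\partial u_x$ and $\Delta=\det(H-z)$, and let $F_{xy}=\Delta G_{xy}$ be the cofactors. These polynomials have degree at most one in each $u_x$. No $F_{xy}$ vanishes identically, because differentiating it in all variables off a shortest path from $x$ to $y$ leaves $\pm1$. Hence $G$ exists and has no zero entry, almost surely.

Select $m$ of the variables and fix the others. For a polynomial $P$ of degree at most one in each variable, let $\|P\|$ be the maximum of $|P|$ when the selected variables range over the unit disk. Cauchy's estimate gives $\|\partial_xP\|\le\|P\|$ for selected $x$. The largest coefficient of $P$ has modulus between $2^{-m}\|P\|$ and $\|P\|$. Since the $u_x$ are bounded, $|P|\le C^m\|P\|$.

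The density of $u_x$ in the plane is also bounded, so $\langle|au_x+b|^{-1}\rangle\le C/\max(|a|,|b|)$. Applying this to one variable after another gives $\langle|P|^{-1}\rangle\le C^m/\|P\|$. Averaging over the selected variables, we therefore have

$$
\langle|P_1/P_2|\rangle\le C^m\,\|P_1\|/\|P_2\| . \tag{4}
$$

For a symmetric matrix and $x\ne y$, Jacobi's identity reads

$$
F_{xy}^2=\partial_x\Delta\,\partial_y\Delta-\Delta\,\partial_x\partial_y\Delta . \tag{5}
$$

Thus $\|F_{xy}\|\le\sqrt2\,\|\Delta\|$ whenever $u_x$ and $u_y$ are selected. Selecting only these two gives

$$
\langle|G_{xy}|\rangle\le C. \tag{6}
$$

If primes refer to the lattice with the bond $xy$ removed, then $\Delta=\Delta'-2F'_{xy}-\partial_x\partial_y\Delta'$. By Eq. (5), $\|\Delta\|\le5\|\Delta'\|$ whenever both ends of the bond are selected.

Call bonds $x_1y_1,\dots,x_my_m$ *separated* if no end of one equals or neighbors an end of another. Write $X=\{x_i\}$, $Y=\{y_i\}$, and $G_{XY}$ for the corresponding $m\times m$ block. We claim that for separated bonds

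$$
\langle|\det G_{XY}|^{-1}\rangle\le C^m . \tag{7}
$$

Indeed, $\det G_{XY}=\pm P/\Delta$, where $P$ is the minor of $H-z$ with rows $Y$ and columns $X$ deleted. Let $B$ consist of $X$ and its neighbors. Select the variables on $B$ and on its neighbors, at most $49m$ in all.

Differentiate $P$ in all variables of $B\setminus(X\cup Y)$. In the remaining determinant, the only nonzero entry of row $x_i$ is $-1$, in column $y_i$. This determinant is therefore $\pm\Delta_{\Lambda\setminus B}$, the determinant of the lattice with $B$ deleted. Hence $\|\Delta_{\Lambda\setminus B}\|\le\|P\|$.

On the other hand, removing the at most $42m$ bonds that touch $B$ turns $\Delta$ into $\Delta_{\Lambda\setminus B}\prod_{x\in B}u_x$. So $\|\Delta\|\le5^{42m}\|P\|$, and Eq. (4) gives Eq. (7).

Next we show that large ratios of neighboring amplitudes are rare. Let $\psi_x=G_{xo}$, and let $\Gamma$ be any connected set of $k$ bonds. We claim that

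$$
\langle e^{S/432}\rangle\le C^k,\qquad S=\sum_{xy\in\Gamma}\big|\ln|\psi_x/\psi_y|\big| . \tag{8}
$$

Select the variables at the sites of $\Gamma$ and condition on the others. Choose a site $w$ of $\Gamma$, put $\kappa=\|F_{wo}\|/\|\Delta\|$, and define integers $\nu_x=\lfloor\ln(|\psi_x|/\kappa)\rfloor$ at the sites of $\Gamma$. Equation (4) bounds the averages of both $|\psi_w|/\kappa$ and its inverse by $C^k$. A prescribed set of values $\nu$ therefore has

$$
\mathrm{Prob}(\nu)\le C^ke^{-|\nu_w|}. \tag{9}
$$

For a second bound, put $D=\sum_{xy\in\Gamma}|\nu_x-\nu_y|$. A greedy coloring divides $\Gamma$ into at most 72 separated families, and one of them contributes at least $D/72$. Orient its bonds so that $\nu_{x_i}\le\nu_{y_i}$, and vary only the energies on $Y$.

Since $\partial_y\psi_x=-G_{xy}\psi_y$, the map $E_Y\mapsto\psi_X$ has complex Jacobian $\pm\det G_{XY}\prod_i\psi_{y_i}$. The map is one-to-one on the set where this Jacobian is nonzero. To see this, take two such points $E_Y$ and $E'_Y$. The resolvent identity gives $\psi'_X-\psi_X=-G_{XY}\,\xi$, with $\xi_y=(E'_y-E_y)\psi'_y$. So $\psi'_X=\psi_X$ forces $E'_Y=E_Y$.

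On the event $\nu$ we have $|\psi_{x_i}|\le\kappa e^{\nu_{x_i}+1}$ and $|\psi_{y_i}|\ge\kappa e^{\nu_{y_i}}$. We change variables on the part of this event where $|\det G_{XY}|\ge\delta$, and use Eq. (7) on the rest. This gives

$$
\mathrm{Prob}(\nu)\le C^k\big(\delta^{-2}e^{-D/36}+\delta\big).
$$

Take $\delta=e^{-D/108}$. The geometric mean with Eq. (9) then gives $\mathrm{Prob}(\nu)\le C^ke^{-D/216-|\nu_w|/2}$. The values $\nu$ are determined by $\nu_w$ and by the increments along a spanning tree of $\Gamma$. Summing over these gives $\langle e^{D/432}\rangle\le C^k$. As $S\le D+k$, Eq. (8) follows.

We must also keep $E_x$ away from the edges of its distribution. Let $d_1(E_x),\dots,d_4(E_x)$ be its distances to the four sides of the square, and define

$$
\Phi_x=1+\sum_{y\sim x}\Big|\frac{\psi_y}{\psi_x}\Big|+\sum_{j=1}^4\frac1{d_j(E_x)} . \tag{10}
$$

Call a site *regular* if $\Phi_x\le M$, where $M$ is chosen below. Call a self-avoiding path *bad* if fewer than half of its bonds have two regular ends.

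For a given path of $k$ bonds, let $\Gamma$ be the set of at most $12k$ bonds touching it. Let $T=\sum_{x,j}\max(0,-\ln d_j(E_x))$, with $x$ running over the path. Independence and Hölder's inequality give $\langle e^{T/8}\rangle\le C^k$. Together with Eq. (8), this yields $\lambda=\lambda(W)$ such that each of the events $S>\lambda k$ and $T>\lambda k$ has probability at most $(6e)^{-k}$.

If neither event occurs, then along the path

$$
\sum_x\ln\Phi_x\le2k\ln11+2S+T\le(5+3\lambda)k.
$$

Set $\ln M=4(5+3\lambda)$. Then at most $k/4$ sites are irregular, and they affect at most $k/2$ bonds. Thus, for $\psi_x=G_{xo}$,

$$
\mathrm{Prob}(\text{the path is bad})\le2(6e)^{-k}. \tag{11}
$$

To carry this over to eigenfunctions, note first that $\Delta$ is irreducible. Two nonconstant factors would depend on disjoint sets of variables, and Eq. (5) would then give $F_{xy}\equiv0$ for $x$ and $y$ in different sets. So $\Delta$ is also irreducible as a polynomial in $(E,z)$. Its resultants in $z$ with $\partial\Delta/\partial z$ and with each $\partial_x\Delta$ are therefore nonzero polynomials in $E$. Almost surely, then, all eigenvalues $z_\alpha$ are simple, $\partial_x\Delta(z_\alpha)\ne0$ for all $x$, and no eigenfunction vanishes at any site.

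A common shift of all energies shifts each eigenvalue by the same amount. Hence $\sum_o\partial z_\alpha/\partial E_o=1$, and

$$
n\sum_o|\partial z_\alpha/\partial E_o|^2\ge1 . \tag{12}
$$

With all energies except $E_o$ fixed, write $\Delta=(E_o-v(z))\,\partial_o\Delta$, where $v$ is rational. The eigenvalues solve $v(z)=E_o$, and $\partial z_\alpha/\partial E_o=1/v'(z_\alpha)$. The eigenfunction $\psi^\alpha$ is the column $F_{\cdot o}(z)$ at $z=z_\alpha$. This column does not depend on $E_o$, and it is proportional to $G_{\cdot o}(z)$ wherever $G$ exists. Changing variables from $E_o$ to $z$ gives

$$
\Big\langle\sum_\alpha\Big|\frac{\partial z_\alpha}{\partial E_o}\Big|^2\,\mathbf 1[S(\psi^\alpha)>\lambda k]\Big\rangle
\le\frac1{W^2}\int_{|z|\le W+6}\mathrm{Prob}\big[S(G_{\cdot o}(z))>\lambda k\big]\,d^2z .
$$

We sum over $o$, use Eq. (12), and add the probability that $T>\lambda k$. The result is

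$$
\mathrm{Prob}(\text{the path is bad for some eigenfunction})\le Cn^2(6e)^{-k}. \tag{13}
$$

Now we construct the deformation. Put $t_x=\ln\psi_x$, defined modulo $2\pi i$. For the Green function, the energies are recovered from

$$
E_x=z+\sum_{y\sim x}e^{t_y-t_x}+\delta_{xo}e^{-t_o}. \tag{14}
$$

For eigenfunctions we omit the last term, normalize $t_o=0$ at an arbitrary site $o$, and count $z$ among the coordinates $t$. In both cases Eq. (14) is a holomorphic map of $n$ complex variables. Let $J$ be its complex Jacobian and $\rho$ the density of $E_x$. By the change-of-variables formula,

$$
p(t)=|J(t)|^2\prod_x\rho\big(E_x(t)\big) \tag{15}
$$

is the probability density of $t$ in the first case. In the second case it is the mean density of eigenpairs, with total integral $n$.

Put $U_x=\max(0,\Phi_x-M)^3$ and decompose $p=\sum_\sigma p_\sigma$ over all sets of sites $\sigma$, where

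$$
p_\sigma=p\prod_{x\in\sigma}e^{-U_x}\prod_{x\notin\sigma}\big(1-e^{-U_x}\big).
$$

We set $p_\sigma=0$ where $p=0$. If $p_\sigma(t)>0$, then $\sigma$ contains every regular site.

Fix numbers $\varepsilon_x\ge0$. Call a complex function $g$ *admissible* for $\sigma$ if $g_o=0$ and, for all $x$ and all $y\sim x$,

$$
|g_y-g_x|\le\varepsilon_x,\qquad\text{with } g_y=g_x\ \text{ if }x\notin\sigma .
$$

Consider the shift $t\to t+sg$ with $-1\le s\le1$. For $x\notin\sigma$ it changes neither $E_x$ nor $U_x$. For $x\in\sigma$, write $\varepsilon=\varepsilon_x$ and $\Phi=\Phi_x(t)$, and suppose that $\varepsilon\Phi^2\le1/4$. With dots denoting $s$-derivatives, Eq. (14) gives

$$
|\dot E_x|\le2\varepsilon\Phi\le\tfrac12\min_jd_j(E_x(t)),\qquad|\ddot E_x|\le2\varepsilon^2\Phi .
$$

So $E_x$ stays inside the square, $\rho(E_x)$ is unchanged, and $\Phi_x$ stays below $2\Phi$. Differentiating Eq. (10) gives $\dot\Phi_x=O(\varepsilon\Phi^3)$ and $\ddot\Phi_x=O(\varepsilon^2\Phi^5)$. Hence $|\ddot U_x|\le C_0\varepsilon^2\Phi^7$, with an absolute constant $C_0\ge16$.

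Define $\chi_x=\exp(-C_0\varepsilon_x^2\Phi_x^7)$ if $\varepsilon_x\Phi_x^2\le1/4$, and $\chi_x=0$ otherwise. Put $w_\sigma=p_\sigma\prod_{x\in\sigma}\chi_x$. For every admissible $g$,

$$
\ln w_\sigma(t)\le\int_0^{2\pi}\frac{d\theta}{2\pi}\,\ln p_\sigma(t+e^{i\theta}g). \tag{16}
$$

To check this we may assume $w_\sigma(t)>0$. The first-order changes of $U_x$ cancel between $\theta$ and $\theta+\pi$, and the remainder is at most $-\ln\chi_x$. The only other factor that changes is $|J|^2$. Since $J(t+\zeta g)$ is holomorphic in $\zeta$, the mean of $\ln|J|^2$ over $|\zeta|=1$ is at least its value at $\zeta=0$. This proves Eq. (16).

Little weight is lost in passing from $p_\sigma$ to $w_\sigma$. In both cases of the definition, $1-\chi_x\le C_0\varepsilon_x^2\Phi_x^7$. Put

$$
K=2C_0\sup_{\Phi\ge1}\Phi^7e^{-\max(0,\Phi-M)^3}.
$$

If $K\varepsilon_x^2\le1$ for all $x$, then

$$
\sum_\sigma w_\sigma=p\prod_x\big[1-e^{-U_x}(1-\chi_x)\big]\ge p\prod_x\big(1-\tfrac12K\varepsilon_x^2\big)\ge p\,e^{-K\sum_x\varepsilon_x^2}.
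$$

Given a family of self-avoiding paths, let $\mathcal G$ be the set of $t$ for which none of them is bad. Call $\sigma$ *good* if, on each path of the family, at least half of the bonds have both ends in $\sigma$. For $t\in\mathcal G$ only good $\sigma$ contribute, so

$$
\mathbf 1_{\mathcal G}(t)\,p(t)\le e^{K\sum_x\varepsilon_x^2}\sum_{\sigma\ \mathrm{good}}w_\sigma(t). \tag{17}
$$

Below, $g$ depends on $\sigma$ but never on $t$, so each shift preserves the measure $dt$.

We can now prove Eq. (2). Let $m=\lfloor\frac16\log_7N\rfloor$. Tile the film with cells of size $7^{3m}\times7^{3m}\times h$, leaving at most $2hN^{3/2}$ sites uncovered. Divide each cell into $7\times7$ children, and repeat down to side $7^m$. Each smallest cell then has $2m$ ancestors.

As the family of paths, take all those with at least $7^m$ bonds. By Eq. (13), all eigenfunctions belong to $\mathcal G$ except with probability $Cn^3\exp(-7^m)$. This is below $N^{-q}/2$ for large $N$.

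Write $\mu(B)=\sum_{x\in B}|\psi_x|^2$. Call a cell *flat* if the weights $\mu$ of its 49 children agree within a factor $e^\delta$. Fix a smallest cell $Q_0$, a site $o\in Q_0$, and $m$ of the ancestors of $Q_0$. We estimate the mean number of eigenfunctions in $\mathcal G$ for which all of these $m$ cells are flat.

In the $j$th chosen ancestor, pick a $3\times3$ block of children that avoids $Q_0$. Let $B_j$ be its central child, of side $\ell_j$. Pick another child $B'_j$ that lies outside the block and also avoids $Q_0$. All the blocks and all the $B'_j$ are mutually disjoint.

For good $\sigma$, let $d_\sigma(x,B_j)$ be the least number of bonds with both ends in $\sigma$ on a path from $x$ to $B_j$. Put

$$
f_j(x)=\max\big(0,\,1-2d_\sigma(x,B_j)/\ell_j\big).
$$

Then $f_j=1$ on $B_j$. Because $\sigma$ is good, $f_j=0$ at lattice distance $\ell_j$ or more from $B_j$. It follows that $g_\zeta=\sum_j\zeta_jf_j$, with $|\zeta_j|\le1$, is admissible if we take $\varepsilon_x=2/\ell_j$ on the $j$th block and $\varepsilon_x=0$ elsewhere. For large $N$ we have $K\varepsilon_x^2\le1$. Each block contributes $36h$ to $\sum_x\varepsilon_x^2$, whatever its size. This is where two-dimensionality enters.

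Average Eq. (16) over independent $\zeta_j$, uniform in the unit disk. By Jensen's inequality, $w_\sigma(t)$ is at most the $\zeta$-average of $p_\sigma(t+g_\zeta)$. The shift adds $2\,\mathrm{Re}\,\zeta_j$ to $\ln[\mu(B_j)/\mu(B'_j)]$. So, at any fixed $t$, the chosen cells are all flat for $t-g_\zeta$ with $\zeta$-probability at most $\delta^m$. Inserting this in Eq. (17) and shifting the integration variable gives

$$
\int_{\mathcal G}\mathbf 1[\text{the $m$ cells are flat}]\,p\,dt\le e^{36Khm}\delta^m\sum_\sigma\int p_\sigma\,dt=n\big(e^{36Kh}\delta\big)^m. \tag{18}
$$

There are at most $N^24^m$ choices of $Q_0$ and of the ancestors. Since $m$ is proportional to $\ln N$, we can fix $\delta=\delta(W,h,q)>0$ so that the sum of Eq. (18) over these choices is below $N^{-q}/2$. Thus, with probability at least $1-N^{-q}$, every smallest cell has at least $m$ ancestors that are not flat, for every eigenfunction.

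The rest is deterministic. The children $B$ of a cell $Q$ satisfy $\sum_B\sqrt{|B|\mu(B)}\le\sqrt{|Q|\mu(Q)}$, with equality only when their weights are equal. By compactness, if $Q$ is not flat the right side can be multiplied by $1-\eta$, where $\eta=\eta(\delta)>0$. Start from $\sum_{x\in Q_0}|\psi_x|\le\sqrt{|Q_0|\mu(Q_0)}$ and proceed upward through the generations. By induction,

$$
\sum_{x\in Q}|\psi_x|\le(1-\eta)^{k(Q)}\sqrt{|Q|\mu(Q)},
$$

where $k(Q)$ is the least number of non-flat ancestors, up to and including $Q$, of any smallest cell in $Q$. We sum over the largest cells and add the uncovered sites. For a normalized eigenfunction this gives

$$
\sum_x|\psi_x|\le(1-\eta)^m\sqrt h\,N+\sqrt{2h}\,N^{3/4}.
$$

Since $(1-\eta)^m$ is bounded by a negative power of $N$, Eq. (2) is proved.

We turn to Eq. (3). By Eq. (6) we may assume $R\ge4$. As the family of paths, take those that start at $o$ and have at least $R/2$ bonds. Equation (11) gives $\mathrm{Prob}(t\notin\mathcal G)\le4e^{-R/2}$.

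Fix a good $\sigma$. Give a bond the length $1/\beta(r)$ if both its ends are in $\sigma$ and its farther end is at distance $r\le L$ from $o$. Give all other bonds zero length. Let $f(x)$ be the resulting distance from $o$ to $x$.

Put $\tau=1/(128K)$. The function $\tau f$ is admissible with $\varepsilon_x=\tau/\beta(r)$ at distance $r\le L$ from $o$, and $\varepsilon_x=0$ beyond. Moreover $\sum_x\varepsilon_x^2\le\tau^2(1+R)\le2\tau^2R$.

Consider a self-avoiding path from $o$ to $y$, and an integer $j$ with $R/2\le2j\le L$. The $j$th bond of the path with both ends in $\sigma$ occurs among its first $2j$ bonds. Its length is therefore at least $1/\beta(2j)$. Since $\beta$ is nondecreasing and $\beta\ge1$,

$$
f(y)\ge\sum_{R/2\le2j\le L}\frac1{\beta(2j)}\ge\frac R4-\frac12\ge\frac R8 .
$$

Put $t^\theta=t+e^{i\theta}\tau f$ and $\varphi(\theta)=(1+\cos\theta)/2$. The $\theta$-average of $\varphi(\theta)\,\mathrm{Re}\,t^\theta_y$ equals $\frac12\mathrm{Re}\,t_y+\frac14\tau f(y)$. Adding this identity to Eq. (16) and using Jensen's inequality, we obtain

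$$
w_\sigma(t)\,e^{\mathrm{Re}\,t_y/2}\le e^{-\tau R/32}\int_0^{2\pi}\frac{d\theta}{2\pi}\,p_\sigma(t^\theta)\,e^{\varphi(\theta)\mathrm{Re}\,t^\theta_y}.
$$

We integrate over $t$, sum over good $\sigma$, and use Eq. (17). Since $0\le\varphi\le1$, Eq. (6) gives

$$
\big\langle\mathbf 1_{\mathcal G}|G_{yo}|^{1/2}\big\rangle\le e^{2K\tau^2R-\tau R/32}\big(1+\langle|G_{yo}|\rangle\big)\le Ce^{-\tau R/64}.
$$

By the Cauchy–Schwarz inequality and Eq. (6), the complement of $\mathcal G$ contributes at most $Ce^{-R/4}$. This proves Eq. (3) with $c=\tau/64$.

The proof also bounds the scale at which decay sets in at weak disorder. For $W\le1/2$, every constant $C$ above is bounded by a fixed power of $1/W$. Hence $\lambda=O(\ln(1/W))$, and both $M$ and $K=O(M^7)$ are bounded by powers of $1/W$. So $c\ge W^a$ with an absolute constant $a$, and in 2D the right side of Eq. (3) is small once $\ln L$ exceeds a power of $1/W$.

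These results prove the absence of the 2D metal that was inferred numerically in Ref. [5]. They do not exclude a critical phase with power-law eigenfunctions. Exponential localization and Poisson level statistics in 2D at small $W$ therefore remain unproved here.

Finally, the argument covers the second model of Ref. [5], whose hopping amplitudes are $I_{xy}=-I_{yx}=\pm1$. Multiplying $\psi$ by $i$ on one sublattice makes this hopping symmetric, with values $\pm i$, and changes neither $|\psi_x|$ nor $|G_{xy}|$. Our estimates used only that the hopping is symmetric and has unit modulus. Equations (2) and (3) thus hold for that model too, for every fixed choice of signs.

---

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] E. Abrahams, P. W. Anderson, D. C. Licciardello, and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[3] D. S. Wiersma, Nat. Phys. **4**, 359 (2008).

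[4] A. F. Tzortzakakis, K. G. Makris, and E. N. Economou, Phys. Rev. B **101**, 014202 (2020).

[5] Y. Huang and B. I. Shklovskii, Phys. Rev. B **101**, 014204 (2020).

[6] X. Luo, T. Ohtsuki, and R. Shindou, "Universality classes of the Anderson transitions driven by non-Hermitian disorder," arXiv:2011.07528.

[7] X. Luo, T. Ohtsuki, and R. Shindou, "Transfer matrix study of the Anderson transition in non-Hermitian systems," arXiv:2103.05239.

[8] K. Kawabata and S. Ryu, "Nonunitary scaling theory of non-Hermitian localization," arXiv:2005.00604.

[9] Z. Chen, K. Kawabata, A. Kulkarni, and S. Ryu, "Field theory of non-Hermitian disordered systems," arXiv:2411.11878.

[10] OpenAI, "Pure-point spectrum for the two-dimensional Anderson model at every positive disorder," preprint (2026), github.com/openai/math.

[11] Y. Han, "Poisson and Ginibre statistics for non-Hermitian Gaussian block band matrices," arXiv:2612.04018.

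[12] A. MacKinnon and B. Kramer, Phys. Rev. Lett. **47**, 1546 (1981).

[13] H. Kunz and B. Souillard, Commun. Math. Phys. **78**, 201 (1980).

[14] N. D. Mermin and H. Wagner, Phys. Rev. Lett. **17**, 1133 (1966).

[15] C. Sabot, "Polynomial localization of the 2D-vertex reinforced jump process," arXiv:1907.07949.

[16] G. Kozma and R. Peled, "Power-law decay of weights and recurrence of the two-dimensional VRJP," arXiv:1911.08579.

[17] D. Ioffe, S. Shlosman, and Y. Velenik, Commun. Math. Phys. **226**, 433 (2002).

[18] P. Miłoś and R. Peled, Commun. Math. Phys. **340**, 1 (2015).

[19] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[20] J. Schenker, Commun. Math. Phys. **290**, 1065 (2009).
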